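# Optimal bounds in the random Hall–Paige theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Müyesser and Pokrovskiy proved that three equal-sized subsets of a finite group admit a complete mapping if they are close to random and satisfy the Hall–Paige condition. We determine how sparse the random sets may be, and how much they may be changed. For random $m$-subsets of any group of order $n$, their theorem holds with an error of order $m^2/n$ whenever $m\ge(1+\varepsilon)\sqrt{n\log n}$. Both bounds are best possible. For $m\le cn$ we find the largest permissible error up to an additive constant. We also show that, in every group, a random triple satisfying the Hall–Paige condition has a complete mapping as soon as it has no isolated element.

## 1 Introduction

This paper concerns complete mappings between subsets of a finite group. Let $G$ have order $n$, and let $X,Y,Z\subseteq G$ have equal size. A **complete mapping** of $(X,Y,Z)$ is a bijection $\varphi\colon X\to Y$ for which $x\mapsto x\varphi(x)$ is a bijection onto $Z$. It can exist only if
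$$\sum X+\sum Y=\sum Z\quad\text{in }G^{\mathrm{ab}}=G/G'.$$
We call a triple of equal-sized sets with this property **admissible**. The **distance** between two triples is the total size of the three symmetric differences.

Hall and Paige [8] conjectured that admissibility suffices when $X=Y=Z=G$. Wilcox, Evans and Bray [16, 6, 2] proved this, and Eberhard, Manners and Mrazović [5] gave an analytic proof for large groups. Müyesser and Pokrovskiy found the following extension, and used it to settle several old problems.

**Theorem 1.1** ([14])**.** *Let $p\ge n^{-1/10^{105}}$, and let $R$ be a triple of independent $p$-random subsets of $G$. With high probability, every admissible triple within distance $p^{10^{30}}n/(\log n)^{10^{30}}$ of $R$ has a complete mapping.*

They noted that an error much larger than $p^2n$ is impossible, and asked for the best bound. For $p=1$, Lu, Wang and Zhang [12] recently found the asymptotically sharp answer. Their theorem concerns sets of density above $2/3$, or above $1/2$ in quasirandom groups.

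We treat all densities. The **resilience** $\operatorname{res}(R)$ is the least distance from $R$ to an admissible triple with no complete mapping. To describe it, fix one variable in $xy=z$ to be any element of $G$, and count the solutions with the other two variables in the corresponding sets of $R$. Let $\delta(R)$ be the least of these $3n$ counts.

**Theorem 1.2** (Main result)**.** *There is an absolute constant $c>0$, and for each $\varepsilon>0$ a constant $c_\varepsilon>0$, such that the following holds. Let $G$ be a group of order $n$, and let $R$ be a triple of independent uniformly random $m$-subsets of $G$.*

*(a) If $\sqrt n\le m\le cn$, then with high probability*
$$\tfrac32\delta(R)\le\operatorname{res}(R)\le\tfrac32\delta(R)+10.$$

*(b) If $(1+\varepsilon)\sqrt{n\log n}\le m\le n$, then with high probability $\operatorname{res}(R)\ge c_\varepsilon m^2/n$.*

We always have $\delta(R)\le m^2/n$, and $\delta(R)=0$ with high probability if $m\le(1-\varepsilon)\sqrt{n\log n}$. So the range in (b) and the order of its bound are both optimal. For $\sqrt{n\log n}\ll m\ll n$, part (a) gives $\operatorname{res}(R)=(\frac32+o(1))m^2/n$.

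**Corollary 1.3.** *Theorem 1.1 holds for all $p\ge(1+\varepsilon)\sqrt{\log n/n}$ with distance $c'_\varepsilon p^2n$, for some $c'_\varepsilon>0$.*

We prefer $m$-subsets because, when $p\ll n^{-1/3}$, the sizes of $p$-random sets typically differ by more than $p^2n$.

### 1.1 Further results

A constant proportion of the elements may be deleted, provided that none of the others loses nearly all its solutions.

**Theorem 1.4.** *For every $\gamma>0$ there is $c>0$ such that, if $\sqrt{\frac13n\log n}\le m\le cn$, the following holds with high probability. Suppose an admissible triple is obtained from $R$ by deleting at most $cm$ elements, and each of its elements lies in at least $\gamma m^2/n$ of its solutions to $xy=z$. Then it has a complete mapping.*

We can also locate the threshold when no changes are allowed. An element of a triple is **isolated** if it lies in no solution.

**Theorem 1.5.** *Let $\sqrt n\le m=o(n)$. With high probability, a uniformly random admissible triple of $m$-subsets of $G$ has a complete mapping if and only if it has no isolated element. The probability of a complete mapping tends to $0$ if $m\le(1-\varepsilon)\sqrt{\frac12n\log n}$, and to $1$ if $m\ge(1+\varepsilon)\sqrt{\frac12n\log n}$.*

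### 1.2 Organisation of the paper

Section 2 sketches the proof, and Section 3 collects tools. In Section 4 we state a technical form of the main theorem and deduce Theorems 1.2 and 1.4 and Corollary 1.3. Section 5 proves the technical form. Section 6 proves Theorem 1.5, and Section 7 discusses what remains open.

## 2 Proof strategy for the main result

As in [14], we look for a perfect matching in a hypergraph. The proofs in [12, 14] build absorbers from small configurations with two perfect matchings. We cannot expect a supply of these when degrees are logarithmic. Instead, we show that well-behaved sets without a perfect matching are exponentially rare, so rare that a union bound over all deletions succeeds.

Suppose they are not rare. Each has many almost perfect matchings. So there is a small fixed set $P$ of **holes** such that $P\cup V(M)$ is a counterexample for many matchings $M$. Deleting an edge from a counterexample gives another counterexample, and we allow such deletions at a cost. We then choose $P$ to maximise a weighted count of the matchings $M$, with a penalty for each hole.

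An entropy argument shows that the resulting distribution of $V(M)$ barely changes when a random edge is added or removed. Using associativity, we combine such moves to replace six holes by three with the same product. This loses only a constant factor in the count, contradicting the choice of $P$.

The use of large entropy to show that edges have nearly equal weights comes from Johansson, Kahn and Vu [11]. Fixing vertices to optimise a density resembles the reduction to spread families in [1]. As in [14], a theorem of Gallagher handles commutators. We use neither Theorem 1.1 nor the Hall–Paige theorem.

## 3 Preliminaries

Throughout, $p=m/n$ and $d=m^2/n$. We abbreviate "with high probability" to whp. Two distributions are **close** if their total variation distance is $o(1)$.

### 3.1 The multiplication hypergraph

Let $H$ have vertex set $V=G_1\sqcup G_2\sqcup G_3$, three copies of $G$, and edges $(x,y,z)$ with $xyz=1$. Vertices of $G_i$ have **type** $i$. We identify $(X,Y,Z)$ with the vertex set $X\sqcup Y\sqcup Z^{-1}$ and with the hypergraph it induces. Complete mappings then become perfect matchings. A set is admissible when it is **balanced** (its parts have equal size) and its product lies in $G'$.

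A **word** is a sequence of vertices whose types increase by one modulo $3$. It is **closed** if its length is divisible by $3$ and its product is $1$. Cyclic shifts of closed words are closed, and closed words of length three are edges. Whenever we count or sample words, the initial type is fixed.

A **link** of $v$ is a word $uw$ such that $vuw$ is closed. The links of $v$ are pairwise disjoint, and each word of length two is a link of exactly one vertex. For any $v\in V$, let $\deg_S(v)$ count the links of $v$ inside $S$. The vertices of these links are the **neighbours** of $v$ in $S$. Thus $\delta(R)=\min_{v\in V}\deg_R(v)\le d$.

Let $\Phi(S)$ be the number of perfect matchings of $S$, and put $\phi(S)=d^{-|S|/3}\Phi(S)$.

**Theorem 3.1** (Gallagher [7])**.** *Every element of $G'$ is a product of at most $1+\log_4n$ commutators.*

### 3.2 Regular and flat sets

Given $\theta>0$ and $U\subseteq S$, let $h_S(U)$ be the set of vertices of $S$ having at least $\theta d$ links in $S$ that meet $U$.

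**Definition 3.2.** A balanced set $S$ is **$(\theta,L,\xi)$-regular** if the following hold.

- **(R1)** Its parts have size between $(1-\xi)m$ and $m$, and
$$\sum_{v\in V}|\deg_S(v)-d|\le\xi nd,\qquad\sum_{v\in S}|\deg_S(v)-d|\le\xi md.$$
- **(R2)** $\deg_S(v)\le Ld$ for all $v\in V$.
- **(R3)** $|h_S(U)|\le L|U|/d$ whenever $U\subseteq S$ and $|U|\le m/L$.
- **(R4)** $\deg_S(v)\ge10\theta d$ for all $v\in S$.

When $d\to\infty$, we call a balanced set **flat** if its parts have size $(1+o(1))m$, the two sums in (R1) are $o(nd)$ and $o(md)$, and all degrees are $O(d)$. Adding or deleting one vertex changes these sums by $O(m)$ and $O(d)$ respectively. So a flat set stays flat after a balanced deletion of $o(m)$ vertices or a balanced addition of $O(1)$ vertices.

**Lemma 3.3.** *Let $T$ be flat.*

*(a) $T$ has $(1+o(1))md$ edges. A uniform vertex of $T\cap G_i$, followed by a uniform link of it in $T$, is close to a uniform edge of $T$.*

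*(b) A uniform link in $T$ of a uniform vertex of $G_i$ is close to a uniform word of length two in $T$.*

*(c) For each $g\in G$, there are $(1+o(1))m^6/n$ words $w_1\dots w_6$ in $T$ with product $g$. For a uniform such word, the product $w_1w_2$ and the letter $w_6$ are jointly close to uniform on $G$ and on the relevant part of $T$.*

*Proof.* Parts (a) and (b) restate the bounds on the two sums. For (c), fix $w_3$, $w_6$ and the product $s=w_1w_2$. This determines $s'=w_4w_5$, and $s\mapsto s'$ is a bijection. There are $\deg_T(s^{-1})\deg_T(s'^{-1})$ completions, with the appropriate types. By flatness, the absolute deviations of these numbers from $d^2$ sum over $s$ to $o(nd^2)$. ∎

The next lemma is a version of the usual analysis of the random greedy matching; compare [15].

**Lemma 3.4.** *A flat set $T$ contains at least $d^j\mathrm e^{-2m-o(m)}$ matchings with $j$ edges, for some $j=m-o(m)$.*

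*Proof.* Fix $0<\zeta\ll\eta\ll1$. Implicit constants may depend on $\eta$. Put $m_i=|T|/3-i$, $d_i=d(m_i/m_0)^2$ and $j=\lfloor(1-\eta)m_0\rfloor$. Starting from $T_0=T$, repeatedly delete the vertices of a uniform edge, obtaining $T_1,\dots,T_j$. At step $i$ put $x_v=\deg_{T_i}(v)-d_i$ and $D_i=\sum_{v\in T_i}x_v^2$. Stop early if $D_i>\zeta md^2$.

Before stopping, $T_i$ has $E_i=m_id_i+O(\sqrt{mD_i})$ edges. Let $\Delta_v\le3$ count the links of $v$ in $T_i$ met by the next edge. With $u$ ranging over the neighbours of $v$,
$$\mathbb E\Delta_v=E_i^{-1}\Big((2d_i-1)\deg_{T_i}(v)+\sum_ux_u\Big).$$
Since $d_i-d_{i+1}=2d_i/m_i+O(1/m)$, we obtain $\mathbb E\Delta_v^2=O(d/m)$ and
$$|\mathbb E\Delta_v-(d_i-d_{i+1})|=O\Big(\frac{1+|x_v|+\sqrt{D_i/m}}m+\frac1{md}\sum_u|x_u|\Big).$$
Expand $D_{i+1}\le\sum_{v\in T_i}(x_v-\Delta_v+d_i-d_{i+1})^2$ and use $2|x_ux_v|\le x_u^2+x_v^2$. This gives
$$\mathbb E[D_{i+1}\mid T_i]\le(1+O(1/m))D_i+O(d).$$
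As $D_0=o(md^2)$, Markov's inequality for the stopped process shows that whp it does not stop early. Hence there are at least $\frac1{2\,j!}\prod_{i<j}(1-O(\sqrt\zeta))m_id_i$ matchings with $j$ edges. Let $\zeta$ and then $\eta$ tend to zero slowly, and apply Stirling's formula. ∎

We also need the entropy bound of Cuckler–Kahn [4] and Luria [13], in a stability form.

**Lemma 3.5.** *If $T$ is flat and $\phi(T)\ge\mathrm e^{-2m-o(m)}$, then $\phi(T\setminus e)=(1+o(1))\phi(T)$ for all but $o(md)$ edges $e$ of $T$.*

*Proof.* Let $M$ be a uniform perfect matching of $T$ and put $q_e=\mathbb P(e\in M)$, so that $\phi(T\setminus e)/\phi(T)=dq_e$. Give the vertices $x\in T\cap G_1$ independent uniform labels in $[0,1]$, and reveal their edges $e_x\in M$ in decreasing order of label. Let $Q_x$ be the total $q$-weight of the edges at $x$ that avoid all earlier edges. By Gibbs' inequality, the conditional entropy of $e_x$ is at most $\mathbb E\log(Q_x/q_{e_x})$.

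Fix $M$ and the label $t$ of $x$. Every other edge at $x$ meets two distinct edges of $M\setminus\{e_x\}$, so it contributes to $Q_x$ with probability $t^2$. Jensen's inequality gives
$$\log\Phi(T)\le\sum_eq_e\Big(\log\frac1{q_e}+\int_0^1\log(q_e+t^2)\,dt\Big)\le\sum_eq_e\Big(\log\frac1{q_e}-2+\pi\sqrt{q_e}\Big).$$
Put $\psi(y)=y\log y-y+1\ge0$. Since $\sum q_e=|T|/3$ and there are $(1+o(1))md$ edges,
$$d^{-1}\sum_e\psi(dq_e)\le o(m)+\pi\sum_eq_e^{3/2}.$$
Edges with $q_e\le d^{-1/2}$ contribute $o(m)$ on the right. The others satisfy $q_e^{3/2}=o(\psi(dq_e)/d)$. Thus $\sum\psi(dq_e)=o(md)$, which implies the lemma. ∎

### 3.3 Random sets

From now on $R\subseteq V$ has independent uniform parts of size $m$. A fixed set $J$ lies in $R$ with probability at most $p^{|J|}$. For $\Gamma\subseteq G_k$, the variable $|\Gamma\cap R|$ has mean $\nu=p|\Gamma|$ and variance at most $\nu$. For $t>0$ and $0<\gamma<1$, Chernoff's bounds [10, Theorem 2.10] give
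$$\mathbb P(|\Gamma\cap R|\ge t)\le(\mathrm e\nu/t)^t,\qquad\mathbb P(|\Gamma\cap R|\le\gamma\nu)\le\mathrm e^{-(1-\gamma\log(\mathrm e/\gamma))\nu}.\tag{1}$$

For $v\notin G_k$, let $\Gamma_k(v)$ consist of the $m$ vertices of $G_k$ that form an edge with $v$ and a vertex of $R$. This set is independent of $R\cap G_k$, and $\deg_R(v)=|\Gamma_k(v)\cap R|$. By (1), whp $\delta(R)=\Omega_\varepsilon(d)$ if $d\ge(1+\varepsilon)\log n$, and $\delta(R)=(1-o(1))d$ if $d\gg\log n$.

**Lemma 3.6.** *Let $d\ge\frac13\log n$. Whp the following hold.*

*(a) $R$ is flat, and $\deg_R(v)\le300d$ for all $v\in V$.*

*(b) $|\Gamma_k(v)\cap\Gamma_k(v')|\le300d$ for all $k$ and distinct $v,v'\notin G_k$. This fails with probability $O(n^{-100})$.*

*(c) If $p$ is small in terms of a fixed $\xi>0$, any two vertices have at most $\xi d$ common neighbours in $R$.*

*Proof.* Part (a) follows from $\mathbb E|\deg_R(v)-d|\le\sqrt d$, Markov's inequality and (1).

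For (b), each $u\in G_k$ determines a pair of distinct vertices, namely those completing edges with $v,u$ and with $v',u$. We are counting the pairs inside $R$. Each pair meets at most two others, so a failure gives $j=\lceil100d\rceil$ disjoint pairs in $R$. This has probability at most $\binom njp^{2j}\le n^{-110}$.

Given (b), the probability of $\xi d/2$ common neighbours of type $k$ is at most $(600\mathrm ep/\xi)^{\xi d/2}\le n^{-3}$. This proves (c). ∎

For (R3) we use small random fingerprints, as is common in work on random Cayley graphs; see for example [3].

**Lemma 3.7.** *For each $\theta\in(0,1)$ there is $L$ such that $R$ satisfies (R3) whp, provided $d\ge\frac13\log n$ and $p\le1/L$.*

*Proof.* Choose constants $1/L\ll\beta\ll\beta'\ll\alpha\ll\theta$. We first show that the following holds whp.

($*$) Let $w,k$ be positive integers with $s:=dw\le\alpha m$ and $s^{1/3}\le k\le s$, and put $\rho=\alpha(k/s)^{1/4}$. Let $A',B'$ be subsets of different parts of $R$, each of size at most $20\rho k$. For $j\in\{1,2\}$, let $D_j$ be the set of vertices with at least $j$ links in $A'\cup B'$. If $|D_j|\le kw$, then $|D_j\cap R|<k/2$.

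Fix $w,k,j$ and expose the two parts. There are at most $(\mathrm em/(20\rho k))^{40\rho k}\le\mathrm e^k(m/s)^{k/10}$ choices of $A',B'$. By (1), each fails with probability at most $(2\mathrm es/m)^{k/2}$. The product is at most $(s/m)^{k/4}$. This is $n^{-\omega(1)}$, because $k\ge s^{1/3}$ and $d\le s\le\alpha m$. So ($*$) holds whp. Assume also Lemma 3.6(b).

Suppose $U$ violates (R3). Put $w=\lceil|U|/(\beta d)\rceil$ and $s=dw\le\alpha m$. By pigeonhole, there are $w$ vertices in one part, each with at least $\theta d/2$ links meeting $U$ in a fixed second part. So $R$ has a set $F$ of $\lceil\theta s/2\rceil$ edges using at most $w$ vertices in the first part and at most $\beta s$ in the second. If $F$ used $k\ge\beta's$ vertices in the third part, it would contradict ($*$) with $j=1$. Thus $F$ spans at most $3\beta's$ vertices.

Repeatedly delete from $F$ a vertex of degree below $200\alpha^{-2}\sqrt{s/r}$, where $r$ is the current number of vertices. This removes at most $400\alpha^{-2}s\sqrt{3\beta'}<|F|$ edges. Let the remaining parts be $A,B,C$, with $|A|\le|B|\le|C|=k$, and define $\rho$ as in ($*$). Then $|A|\le w$ and all degrees are at least $100\rho^{-2}$. Degrees are at most $k$, so $k\ge s^{1/3}$.

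Form $A',B'$ by keeping each vertex of $A,B$ independently with probability $\rho$. Each vertex of $C$ lies in $D_2$ with probability at least $0.9$. By Lemma 3.6(b), $\mathbb E|D_2|\le300\rho^4w^2d\le kw/20$. Markov's inequality gives an outcome with $|A'|,|B'|\le20\rho k$, $|D_2|\le kw$ and $|D_2\cap C|\ge k/2$. This contradicts ($*$). ∎

Put $\gamma_0=10^{-3}$, and call $v\in V$ **low** if $\deg_R(v)<\gamma_0d$.

**Lemma 3.8.** *Each of the following holds whp.*

*(a) If $d\le a\log n$ with $a\in[\frac13,1)$ fixed, then at least $n^{1-a}/2$ vertices of $G_1$ have no link in $R$.*

*(b) If $d\ge0.9\log n$, then $R$ contains no low vertex, and no two low vertices have a common neighbour in $R$.*

*(c) If $0.45\log n\le d\le2\log n$, then $R$ contains at most $n^{0.06}$ low vertices, and no two of them are joined by a path of at most four edges of $R$.*

*Proof.* In (a), monotonicity lets us take $m=\lceil\sqrt{an\log n}\rceil$. Expose $R\cap G_2$, and assume the bound of Lemma 3.6(b) for the sets $\Gamma_3(v)$ with $v\in G_1$. A vertex has no link with probability $(1+o(1))n^{-a}$. Two vertices both have none with probability at most $(1-p)^{2m-300d}=(1+o(1))n^{-2a}$. Now apply Chebyshev's inequality.

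By (1), a vertex is low with probability at most $\mathrm e^{-0.99d}$, independently of whether it lies in $R$. This proves the first assertions of (b) and (c), and all of (b) when $d>2\log n$. Otherwise, for $v\ne v'$ and $|J|\le9$, we claim that
$$\mathbb P(J\subseteq R\text{ and }v,v'\text{ are low})=O(p^{|J|}\mathrm e^{-1.9d}).$$
Choose $k$ with $v,v'\notin G_k$ and expose the other two parts. Except with probability $O(n^{-100})$, the set $(\Gamma_k(v)\cup\Gamma_k(v'))\setminus J$ has $(2-o(1))m$ elements. Condition on $J\cap G_k\subseteq R$ and apply (1) to this set. This proves the claim.

The expected numbers of forbidden configurations in (b) and (c) are therefore $O(n^3p^3\mathrm e^{-1.9d})$ and $O(md^4\mathrm e^{-1.9d})$. For the latter, note that a shortest path with $\ell$ edges has $2\ell+1$ vertices, and $H$ has $O(n^{\ell+1})$ such paths. Both expectations are $o(1)$. ∎

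## 4 The main theorem and its variants

The sum of $p^{|S|}$ over all $S\subseteq V$ is $(1+p)^{3n}$, which is about $\mathrm e^{3m}$ on the exponential scale when $p$ is small. The technical form of our main theorem says that regular counterexamples contribute very little.

**Theorem 4.1.** *For all $\theta>0$ and $L\ge1$ there is $\xi>0$ such that the following holds when $n\ge1/\xi$ and $d\ge\frac13\log n$. The family $\mathcal B$ of admissible $(\theta,L,\xi)$-regular sets with no perfect matching satisfies*
$$\sum_{S\in\mathcal B}p^{|S|}\le\mathrm e^{(3-\xi)m}.$$

*Proof of Theorem 1.4.* Assume $\gamma<1$ and put $\theta=\gamma/10$. Take $L\ge300$ from Lemma 3.7, $\xi$ from Theorem 4.1, and $c$ sufficiently small. By Lemmas 3.6 and 3.7, whp every subset of $R$ described in the theorem is $(\theta,L,\xi)$-regular. For a fixed balanced set $S$ with parts of size $m'\in[(1-c)m,m]$, Stirling's formula gives
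$$\mathbb P(S\subseteq R)=p^{|S|}\prod_{i<m'}\Big(\frac{1-i/m}{1-i/n}\Big)^3\le p^{|S|}\mathrm e^{-(3-\xi/2)m}.$$
So $R$ contains such a member of $\mathcal B$ with probability at most $\mathrm e^{-\xi m/2}$. ∎

*Proof of Theorem 1.2(a).* Write $\delta=\delta(R)$. For the upper bound, take $v$ with $\deg_R(v)=\delta$, say of type 1, and put $k=\lceil\delta/2\rceil$. Delete $k$ vertices from each of the other parts so as to meet all its links. In the first part keep $m-k-4$ vertices other than $v$. Then add $v$ and three further distinct vertices that make the set admissible. These exist, since at most $3mn+3n$ of the $n^2$ triples with a given product contain a repeated or already used element. Now $v$ is isolated, and the distance is at most $3k+8$.

For the lower bound, Lemma 3.8(a) lets us assume $d\ge0.9\log n$. Let $S$ be admissible with $t=|S\triangle R|<\frac32\delta$, and put $D=R\setminus S$ and $Q=S\setminus R$.

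Every vertex has a link in $R\cap S$. Indeed, if the parts of $S$ have size $m-k$, then $t\ge3k$. Destroying all links of a vertex would also give $t\ge k+2(\delta-k)$, and hence $4t\ge6\delta$.

We find a matching in $S$ that covers $Q$, has at most $2d$ edges, and leaves minimum degree at least $\gamma_0d/60$. The remainder is an admissible subset of $R$ missing at most $8pm$ vertices, so Theorem 1.4 completes the proof.

*Case 1: $\delta\le\gamma_0d/6$.* Cover each low vertex of $Q$ using a link in $R\cap S$. These links are disjoint by Lemma 3.8(b). Cover the rest of $Q$ greedily. At most $|D|+2|Q|\le\gamma_0d/2$ vertices of $R$ are ever unavailable. So every vertex that is not low, including every vertex of $R$, retains $\gamma_0d/2$ links.

*Case 2: $\delta>\gamma_0d/6$.* Apply Lemma 3.6(c) with a sufficiently small absolute $\xi$. If $j$ vertices each have at least $r$ links in $R$ meeting a set $U\subseteq R$, then
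$$|U|\ge jr-j^2\xi d.\tag{2}$$
Hence at most one vertex has $0.8\delta$ or more links meeting $D$. If it belongs to $S$, cover it first, using a link in $R\cap S$.

At each later step let $U$ be the set of covered vertices of $R$. An uncovered vertex of $S$ is *urgent* if at least $0.1\delta$ of its links in $R$ meet $U$. Cover an urgent vertex if there is one, and otherwise an uncovered vertex of $Q$, using a link in $R\setminus(D\cup U)$. Stop when there is neither.

While $|U|\le9d$, inequality (2) shows that only $O(1)$ vertices ever become urgent. Each therefore waits $O(1)$ steps, so a link is always available. The process ends within $|Q|+O(1)\le2d$ steps, and every remaining vertex has at least $0.1\delta$ links. ∎

*Proof of Theorem 1.2(b).* For $m\le cn$, combine (a) with $\delta(R)=\Omega_\varepsilon(d)$. For $m>cn$, split $R$ randomly as $R'\sqcup R''$, where $R'$ has parts of size $\lfloor cn/2\rfloor$. Whp $\operatorname{res}(R')=\Omega(n)$. By Lemmas 3.6(a) and 3.4, whp $R''$ has a matching $M$ missing $o(n)$ vertices.

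Given an admissible $S$ at distance $t$ from $R$, remove the edges of $M$ that lie in $S$. The remainder is admissible and lies within distance $4t+o(n)$ of $R'$. It has a perfect matching if $t/n$ is sufficiently small. ∎

*Proof of Corollary 1.3.* Condition on the three sizes, which whp are $(1+o(1))pn$. Delete random elements to reduce them all to the smallest size. An admissible triple within distance $t$ of the original sets forces their sizes to differ by at most $t$. It therefore lies within distance $3t$ of the reduced sets, and Theorem 1.2(b) applies. ∎

## 5 Proof of the main theorem

Suppose that Theorem 4.1 fails for some fixed $\theta$ and $L$. We then have a sequence of instances with $n\to\infty$, $\xi\to0$ and
$$\sum_{S\in\mathcal B}p^{|S|}\ge\mathrm e^{3m-o(m)}.\tag{3}$$
All asymptotic notation refers to this sequence. In particular, the members of $\mathcal B$ are flat.

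### 5.1 Stationary measures

Let $\mu$ be a probability measure on subsets of $V$ such that $T\sim\mu$ is flat whp. Let $\kappa$ be a real function on its support, and put $f(T)=p^{-|T|}\mu(T)$. We use $+$ and $-$ for multisets, and set $f=0$ on multisets with repetitions. Write $T'\simeq T$ if
$$f(T')=(1+o(1))f(T)\quad\text{and}\quad\kappa(T')=\kappa(T)+o(1).$$
We call $(\mu,\kappa)$ **stationary** if whp $T-e\simeq T$, where $T\sim\mu$ and $e$ is a uniform edge of $T$.

For $\ell\in\{3,6\}$, consider two distributions of a pair $(S,W)$.

- In the **inner** law, $S\sim\mu$ and $W$ is a uniform closed word of length $\ell$ in $S$.
- In the **outer** law, $W$ is a uniform closed word of length $\ell$ in $V$, and $S=T+W$ for an independent $T\sim\mu$.

Suppose $S$ is flat and $W$ has distinct letters. By Lemma 3.3,
$$\frac{\text{outer probability of }(S,W)}{\text{inner probability of }(S,W)}=(1+o(1))\frac{f(S-W)}{f(S)}.\tag{4}$$

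**Lemma 5.1.** *If $(\mu,\kappa)$ is stationary and $\ell\in\{3,6\}$, then the two laws are close, and $S-W\simeq S$ whp under either.*

*Proof.* For $\ell=3$ this follows from (4). For $\ell=6$, let $T\sim\mu$ and let $e_1,e_2$ be independent uniform edges of $H$. Let $x\in e_1$ have type 1, let $y\in e_2$ have type 2, and let $e=xyz$ be the edge containing them. Choose a uniform edge $e_3$ of $H$ through $z$, and put $T_i=T+e_1+\dots+e_i$. Distributional statements below hold up to total variation $o(1)$.

Two applications of the case $\ell=3$ show that $T_2\sim\mu$, and that $e_1,e_2$ are independent uniform edges of $T_2$. By Lemma 3.3(a) and (b), $z$ is then uniform in $G_3$ and independent of $T_2$, and $xy$ is a uniform link of $z$ in $T_2$. So $(T_3,e_3)$ has the outer law, and hence the inner law. Thus $z$ is uniform in $T_3\cap G_3$, and $xy$ is uniform among all but one of its links in $T_3$. It follows that $(T_3,e)$ has the inner law. Therefore whp
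$$T\simeq T_1\simeq T_2\simeq T_3\simeq T_3-e.$$

Concatenate the links $e_3-z$, $e_2-y$ and $e_1-x$. The resulting word $W$ has product $z^{-1}y^{-1}x^{-1}=1$. Each of the $n^5$ closed words with this initial type arises from exactly one choice of $(e_1,e_2,e_3)$. So $W$ is uniform and independent of $T$, and $T+W=T_3-e\simeq T$ whp. Now apply (4). Other initial types follow by a cyclic shift. ∎

A **block** is a uniformly random word with prescribed length and product. The next lemma exchanges six blocks for one shorter block.

**Lemma 5.2.** *Let $(\mu,\kappa)$ be stationary and let $v_1\dots v_6$ be a word. Let $W=W_1\dots W_6$, where the $W_i$ are independent blocks of length four, and $W_i$ has the initial type and product of $v_i$. Let $W'$ be a block of length three with the initial type and product of $W$. Let $T\sim\mu$ be independent of $W$, and let $T'\sim\mu$ be independent of $W'$. Then $(T,W)$ and $(T',W')$ can be coupled so that whp*
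$$T+W=T'+W'\quad\text{and}\quad T'\simeq T.$$

*Proof.* We construct such couplings for two moves.

1. Replace consecutive blocks of lengths $a\ge3$, $b\ge4$ and products $g_1,g_2$ by one block of length $a+b-3$ and product $g_1g_2$.
2. Shorten a block of length at least six by three, keeping its product.

Other independent blocks are carried along unchanged. Five moves of the first kind and two of the second then prove the lemma.

Write the affected word as $W^-wW^+$, where $w=w_1\dots w_5$. In the first move, $w$ consists of the last two letters of the first block and the first three of the second. In the second move, $W^-$ is empty. In both cases $w$ is uniform and independent of $T$.

Let $u$ be the letter making $wu$ closed, and put $S=T+w+u$ and $s=w_1w_2$. Choose a uniform link $w'$ of $u$ in $S$, and put $T'=S-u-w'$. Then $w'$ has the same product as $w$, say $g$, and $T'+w'=T+w$.

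By Lemmas 5.1 and 3.3(c), up to total variation $o(1)$ we have $S\sim\mu$, the letter $u$ is uniform in its part of $S$, and $s$ is uniform in $G$ and independent of both. By Lemma 3.3(a), $(S,w'u)$ is then close to the inner law for $\ell=3$. Applying Lemma 5.1 again, $T'\simeq S\simeq T$ whp. Moreover, $(T',w',s)$ is close to a triple of independent variables with $T'\sim\mu$ and $w',s$ uniform.

In the first move, given $(T',w',s)$, the words $W^-$ and $W^+$ are independent blocks with products $g_1s^{-1}$ and $g^{-1}sg_2$. Averaging over $s$ shows that $W^-w'W^+$ is close to a block with product $g_1g_2$, independent of $T'$. In the second move, $W^+$ is uniform subject to the total product, so the corresponding conclusion is immediate. ∎

### 5.2 The cost of deleting edges

We need to delete edges from members of $\mathcal B$ without creating vertices of small degree. Let $\varepsilon=o(1)$ be a positive parameter, to be chosen in Section 5.3, and put $K=18000L+1$.

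A **record** for a set $S'$ consists of a set $S\in\mathcal B$ containing $S'$, and sets $U_0,U_1\subseteq S$, such that:

- $S\setminus S'$ has a perfect matching and is contained in $U_0\cup U_1$;
- for $i=0,1$, each vertex of $S'$ has at most $2\theta d$ links in $S$ meeting $U_i$;
- $|U_1|\le m/L$.

Its cost is
$$\varepsilon|U_0|+K|U_1|-6000\,|h_S(U_1)\setminus S'|\log n.$$
By (R3) and $d\ge\frac13\log n$, this is at least $\varepsilon|U_0|+|U_1|$. Let $\operatorname{cost}(S')$ be the least cost of a record, or $\infty$ if there is none.

Members of $\mathcal B$ have cost zero. A set of finite cost is admissible, has minimum degree at least $6\theta d$, and has no perfect matching. Call $S'$ **cheap** if its cost is at most $2\varepsilon^2m$. A cheap set is a member of $\mathcal B$ with $o(m)$ vertices deleted. Call $S'$ **safe** if deleting the vertices of any matching with at most twelve edges raises its cost by at most $36K$.

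**Lemma 5.3.** *Let $S'$ be cheap.*

*(a) All but $o(md)$ edges $e$ of $S'$ satisfy $\operatorname{cost}(S'-e)\le\operatorname{cost}(S')+3\varepsilon$.*

*(b) If $S'$ is not safe, it contains a nonempty matching $N$ with*
$$\operatorname{cost}(S'\setminus V(N))\le\operatorname{cost}(S')-2000|N|\log n.$$

*Proof.* Take an optimal record and write $h=h_S$. By (R2) and (R3), the vertices of $h(U_0)$ have at most $2L^2|U_0|=o(m)$ neighbours in $S$. Any edge avoiding these can be deleted and added to $U_0$. This proves (a).

If $h(U_1)\cap S'$ is empty, any twelve disjoint edges can be deleted and added to $U_1$, so $S'$ is safe. Otherwise we run the following procedure, which resembles Haxell's alternating tree argument [9].

Start with $A_0=U_1$, with $A_t=\emptyset$ for $t\ge1$, and with $N$ empty. While some $v\in h(A_0)\cap S'$ is uncovered by $N$, take the largest $t$ with $v\in h(A_{t-1})$. Since $v\notin h(A_t)$, it has a link in $S'$ avoiding $A_t$. Insert the resulting edge into $N$, giving it *level* $t$ and *owner* $v$, and discard the at most two edges of $N$ that it meets. Add its vertices to each of $A_0,\dots,A_t$. The discarded edges have level below $t$, because all edges of level at least $t$ lie in $A_t$.

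At any stage, let $a_t$ count the insertions so far of level at least $t$. Then $|A_t|\le3a_t$ for $t\ge1$, and $|A_0|\le|U_1|+3a_1$. The surviving edges of level $t$ have distinct owners in $h(A_{t-1})\cap S'$, and at most $2a_{t+1}$ edges of level $t$ have been discarded. Hence
$$a_t\le|h(A_{t-1})\cap S'|+3a_{t+1}.$$

Put $\eta=L/d=o(1)$. As long as $|A_0|\le m/L$, property (R3) gives $a_t\le3\eta a_{t-1}+3a_{t+1}$ for $t\ge2$. Downward induction gives $a_{t+1}\le6\eta a_t$ for all $t\ge1$. Therefore
$$a_1\le2|h(A_0)\cap S'|\le2\eta(|U_1|+3a_1).$$
So $a_1\le4\eta|U_1|$ and $|A_0|\le2|U_1|=o(m)$. The condition $|A_0|\le m/L$ thus persists, and the procedure terminates.

At the end, $N$ is nonempty and covers $h(A_0)\cap S'$. So $(S,U_0,A_0)$ is a record for $S'\setminus V(N)$. Its cost exceeds that of the original record by at most
$$3Ka_1-6000\,|h(A_0)\cap S'|\log n\le-2000a_1\log n.$$
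Since $|N|\le a_1$, this proves (b). ∎

### 5.3 Choosing the holes

A **hole word** $P$ has distinct letters, initial type 1, length divisible by three and product in $G'$. We allow the empty word. Let $\operatorname{cl}(P)$ be the least number of commutators needed to express the product of $P$. Put $\lambda=m/n^2$, so that $\lambda d=p^3$, and define
$$\mathcal Z(P)=\sum_M\lambda^{|M|}\exp\big(-\operatorname{cost}(V(M)\cup P)\big),$$
where $M$ ranges over the matchings of $H$ disjoint from $P$. Since $H$ has $n^2$ edges, $\mathcal Z(P)\le\sum_M\lambda^{|M|}\le\mathrm e^m$.

Apply Lemma 3.4 to each member of $\mathcal B$, and fix one ordering of each uncovered set as a hole word. These words have length at most some $k=o(m)$. Summing over them and using (3), we get
$$\sum_Pp^{|P|}\mathcal Z(P)\ge\mathrm e^{-2m-o(m)}\sum_{S\in\mathcal B}p^{|S|}\ge\mathrm e^{m-o(m)}.$$
On the other hand, $\sum_Pp^{|P|}\le\sum_{i\le k}(3m)^i/i!=\mathrm e^{o(m)}$. So some hole word $P_0$ of length $o(m)$ has $\mathcal Z(P_0)\ge\mathrm e^{m-o(m)}$. This estimate uses only members of $\mathcal B$, so it does not depend on $\varepsilon$.

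Choose $\omega\to\infty$ with $\omega\le\log n$ and $\omega|P_0|=o(m)$, and put
$$\Psi(P)=\log\mathcal Z(P)-\omega|P|-100\operatorname{cl}(P)\log n.$$
By Theorem 3.1, $\Psi(P_0)\ge m-o(m)$. Choose $\varepsilon\to0$ so slowly that $\Psi(P_0)\ge m-\varepsilon^2m$ and $\varepsilon^2m\to\infty$.

Now fix a hole word $P$ maximising $\Psi$, and write $\mathcal Z=\mathcal Z(P)$. Then $\mathcal Z\ge\mathrm e^{m-\varepsilon^2m}$ and $|P|=o(m)$. For $T\subseteq V\setminus P$, define
$$\kappa(T)=\operatorname{cost}(T\cup P),\qquad\mu(T)=\mathcal Z^{-1}p^{|T|}\phi(T)\mathrm e^{-\kappa(T)}.$$
Thus $\mu$ is the law of $V(M)$ when $M$ is chosen in proportion to its term in $\mathcal Z$. Terms with $\kappa>2\varepsilon^2m$ contribute at most $\mathrm e^{m-2\varepsilon^2m}=o(\mathcal Z)$. So for $T\sim\mu$, whp $T\cup P$ is cheap and $T$ is flat.

**Claim 5.4.** *The pair $(\mu,\kappa)$ is stationary.*

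*Proof.* Since $\sum_Tp^{|T|}\le\mathrm e^{3m}$, whp $\phi(T)\ge\mathrm e^{-2m-2\varepsilon^2m}$. Let $e$ be a uniform edge of $T$. By Lemmas 3.5 and 5.3(a), whp $\phi(T-e)=(1+o(1))\phi(T)$ and $\kappa(T-e)\le\kappa(T)+3\varepsilon$.

So the ratio (4) for $\ell=3$ is at least $1-o(1)$ whp under the inner law. Both laws have total mass one, so the ratio is in fact $1+o(1)$ whp. As $f=\mathcal Z^{-1}\phi\,\mathrm e^{-\kappa}$, this also gives $\kappa(T-e)=\kappa(T)+o(1)$. ∎

**Claim 5.5.** *For $T\sim\mu$, whp $T\cup P$ is safe.*

*Proof.* Suppose $V(M)\cup P$ is cheap and not safe. Take $N$ from Lemma 5.3(b), put $t=|N|$, and let $M_1$ consist of the at most $3t$ edges of $M$ meeting $N$.

We order $(P\cup V(M_1))\setminus V(N)$ as a hole word $P'$. Divide $P$ into consecutive triples, keep those avoiding $N$ in their original order, and append the other vertices by a fixed rule. Consider the sequence $P$ followed by the edges of $M_1$. Moving at most $18t$ letters to the end turns it into $P'$ followed by the edges of $N$. Each move multiplies the product by a commutator. Hence $\operatorname{cl}(P')\le\operatorname{cl}(P)+18t$ and $|P'|\le|P|+9t$. By maximality, $\mathcal Z(P')\le n^{1809t}\mathcal Z$.

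The term of $M$ in $\mathcal Z$ is at most $n^{-2000t}$ times the term of $M\setminus M_1$ in $\mathcal Z(P')$. For each $t$ there are at most $n^{9t}$ choices of $(N,M_1)$, and these determine $P'$. So the matchings under consideration contribute at most $\sum_{t\ge1}n^{(9+1809-2000)t}\mathcal Z=o(\mathcal Z)$. ∎

**Claim 5.6.** *The word $P$ is closed and has length at least six.*

*Proof.* Suppose $\operatorname{cl}(P)>0$. Choose $a,b\in G$ such that multiplying the product of $P$ on the right by $aba^{-1}b^{-1}$ reduces its commutator length.

Let $V(M)$ be flat. By Lemma 3.3(c), it contains $(1+o(1))dm^4$ words of length six with initial type 1 and any given product. Only $O(m^4)$ of these have two letters in one edge of $M$, or a letter in one of six prescribed edges. So we can choose such words $W_a,W_b$, with products $a,b$, whose letters lie in twelve different edges of $M$.

Form $\overline W_a$ by listing, in reverse order, the links that $M$ gives to the letters of $W_a$. This word has product $a^{-1}$. Define $\overline W_b$ likewise. Then $P'=PW_aW_b\overline W_a\overline W_b$ is a hole word consisting of $P$ and the vertices of the twelve edges, and $\operatorname{cl}(P')<\operatorname{cl}(P)$.

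Removing these edges from $M$ gives a term of $\mathcal Z(P')$ at least as large as the original term. There are at most $n^{24}$ possibilities for $P'$, so one has $\mathcal Z(P')\ge n^{-25}\mathcal Z$. Then $\Psi(P')-\Psi(P)\ge(100-25-36)\log n>0$, a contradiction.

Thus $P$ is closed. If it were empty or an edge, every set $V(M)\cup P$ would have a perfect matching, and $\mathcal Z$ would be zero. ∎

### 5.4 Proof of Theorem 4.1

It remains to shorten $P$. If $T\cup P$ is cheap, then (R3) shows that all but $L|P|/d=o(|P|)$ letters of $P$ have at least $5\theta d$ links in $T$. By averaging, there are six consecutive letters $v_1\dots v_6$ of $P$ that whp all have this property. Let $P^*$ be the set of the other letters. Call $T$ **good** if these six letters have the property and $T\cup P$ is cheap and safe. By Claim 5.5, $T\sim\mu$ is good whp.

Let $T=V(M)$ be good. There are at least $(\theta d)^6$ ways to choose links $u_iw_i$ of the $v_i$ in $T$ so that their twelve vertices lie in different edges of $M$. Indeed, earlier choices exclude $O(1)$ links, and no link of $v_i$ lies within an edge of $M$, since $v_i\notin T$.

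Write these edges as closed words $u_iu_i'u_i''$ and $w_iw_i'w_i''$, and put
$$W_i=w_i'w_i''u_i'u_i'',\qquad W=W_1\dots W_6.$$
The word $W_i$ has the initial type of $v_i$ and product $w_i^{-1}u_i^{-1}=v_i$. Let $T_0$ be $T$ with the twelve edges deleted, and let $\mathcal A$ be the set of all pairs $(T_0,W)$ obtained in this way. Such a pair determines the twelve edges, the links and $T$.

The set $T_0+W+P^*$ is $T\cup P$ with the six edges $v_iu_iw_i$ deleted. By safety,
$$\kappa(T_0)\le\kappa(T)+36K,\qquad\operatorname{cost}(T_0+W+P^*)\le\kappa(T)+36K.\tag{5}$$
Counting matchings together with their chosen links gives
$$\tfrac12(\theta d)^6\mathcal Z\le\lambda^{12}\mathcal Z\sum_{(T_0,W)\in\mathcal A}\mu(T_0)\,\mathrm e^{\kappa(T_0)-\kappa(T)}.$$

Now sample $T_0\sim\mu$, and independently sample $W$ as in Lemma 5.2. There are $n^{18}$ possible words $W$, and $\lambda^{12}n^{18}=d^6$. Hence
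$$\mathbb E\big[1_{\mathcal A}\,\mathrm e^{\kappa(T_0)-\kappa(T)}\big]\ge\theta^6/2.$$
By (5), this random variable is at most $\mathrm e^{36K}$. So with probability $\Omega(1)$ we have $(T_0,W)\in\mathcal A$ and $\kappa(T)\le\kappa(T_0)+O(1)$. On that event, $T_0+W+P^*$ is a set of cost at most $\kappa(T_0)+O(1)$.

By Claim 5.4, Lemma 5.2 applies. It gives $T'\sim\mu$ and an independent word $W'$ of length three such that, with probability $\Omega(1)$, the multiset $T'+W'+P^*$ is a set of cost at most $\kappa(T')+O(1)$. Fix a value of $W'$ for which this probability is still $\Omega(1)$.

Replace $v_1\dots v_6$ by $W'$ in $P$. We obtain a closed hole word $P'$ with $|P'|=|P|-3$ and $\mathcal Z(P')=\Omega(\mathcal Z)$. Therefore
$$\Psi(P')\ge\Psi(P)+3\omega-O(1)>\Psi(P).$$
This contradicts the choice of $P$ and proves Theorem 4.1. ∎

## 6 An application: the threshold for random admissible triples

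*Proof of Theorem 1.5.* Choose $x\in R\cap G_1$ uniformly. Choose $x'\in G_1$ uniformly from the $G'$-coset that puts the product of $R'=R-x+x'$ in $G'$. Conditioning on all of $R$ except one vertex of type 2 shows that $\mathbb P(x'\in R)\le m/(n-m)=o(1)$. Given that $R'$ is a set, all pairs $(R',x')$ are equally likely. So $R'$ is a uniform admissible set, and $x'$ is a uniform vertex of its first part. It suffices to prove the theorem for $R'$.

If $d\ge2\log n$, then $R'$ has a perfect matching whp by Theorem 1.2(b). If $d\le a\log n$ for a fixed $a<1/2$, then Lemma 3.8(a) and $m\ge\sqrt n$ show that whp $R\cap G_1$ contains two isolated vertices. At least one of them is an isolated vertex of $R'$.

Suppose now that $0.45\log n\le d\le2\log n$. Let $J$ be the set of vertices of $R'$ with degree below $\gamma_0d-1$ in $R'$. All of them are low, so whp $|J|\le n^{0.06}+1$ by Lemma 3.8(c). Only $o(m)$ vertices are within four edges of $J$ in $R'$, so whp $x'$ is not among them. By Lemma 3.8(c) again, the vertices of $J\cup\{x'\}$ are then pairwise more than four edges apart.

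If none of them is isolated, choose an edge of $R'$ through each. These edges are disjoint, and deleting them costs any other vertex at most three links. What remains is an admissible subset of $R$, missing $o(m)$ vertices, with minimum degree at least $\gamma_0d-4$. By Theorem 1.4 it has a perfect matching.

Finally, if $d\ge(\frac12+\varepsilon)\log n$, then (1) shows that whp every vertex of $R$ has degree at least two. Since also $x'\notin J$, the set $R'$ has no isolated vertex. ∎

## 7 Concluding remarks

**Dense sets.** For $m>cn$ we have determined only the order of the resilience. The formula in Theorem 1.2(a) cannot hold throughout this range. At $m=n$ it would give $3n/2$, whereas the examples in [12] give resilience at most $n+O(1)$ in cyclic groups.

**Problem 7.1.** What is the supremum of the constants $c$ for which Theorem 1.2(a) holds?

**Counting.** Lemma 3.4 suggests that, above the threshold, a random admissible triple has $((1+o(1))m^2/(\mathrm e^2n))^m$ complete mappings. We have proved only existence.
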